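\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bone}{\mathbf{1}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}

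\title[A chromatic analogue of twisted $K$-theory]{A chromatic analogue of \\ twisted algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We embed the Galois cohomology group $H^{n+1}(k,\Q_p/\Z_p(n))$ of a field $k$ of characteristic zero into the Picard group of Morava $K(n)$-motives, at every prime and every height. This is a higher analogue of the twisting of algebraic $K$-theory by the Brauer group. When $\mu_p\subset k$, sums of the resulting motives are exactly the motives that split over every extension with $K^M_{n+1}/p=0$. As an application, we give a sharp bound on the group of classes of degree $n+1$ that a $K(n)$-isotropic variety can split.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Morava $K$-theories entered algebraic geometry through Voevodsky's first approach to the Milnor conjecture \cite{Voe95}. They were later constructed as motivic spectra by Borghesi \cite{Bor03}, and as oriented theories by means of the algebraic cobordism of Levine and Morel \cite{LM07}. Since then they have been applied to quadratic forms and algebraic groups \cite{SS21}, and to the thick ideals of the motivic stable homotopy category \cite{DV25}.

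The cellular part of chromatic motivic homotopy theory stays close to topology. At height one, Balderrama--Ormsby--Quigley \cite{BOQ23} resolved the $KGL/2$-local sphere over any base containing $1/2$. Their method is to show that equivalences between suitable cellular spectra can be tested over $\C$. Arithmetic of a different kind appears among noncellular objects, where the unit can have nontrivial forms. For instance, a central simple algebra defines a twisted form of algebraic $K$-theory. This embeds the Brauer group in the Picard group of the category of $K$-motives of Merkurjev and Panin \cite{MP97}.

In this paper we construct the corresponding twists at all heights. Topology suggests what they should be. Complex $K$-theory is twisted by $H^3(-;\Z)$, and Morava $K$-theory of height $n$ is twisted by $H^{n+2}(-;\Z)$, as shown at the prime $2$ by Sati and Westerland \cite{SW15} using \cite{RW80}. The arithmetic counterpart of the latter group is the \emph{higher Brauer group}
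\[
\Br_n(k)=H^{n+1}(k,\Q_p/\Z_p(n)).
\]
The group $\Br_1(k)$ is the $p$-primary part of the Brauer group, and $\Br_2(k)$ receives the Rost invariant. The first result in this direction is due to Lavrenov and Sechin \cite{LS25}. Working at the prime $2$, they attached an invertible $K(n)$-motive to each element of $K^M_{n+1}(k)/2\subset\Br_n(k)$, as a summand of the motive of a quadric.

To state our results, fix a prime $p$, a height $n\geq1$, and a field $k$ of characteristic zero. Put $\kappa=\overline{\F}_p$, and let $K=\Omega^*\otimes_{\LL}\kappa$ be the algebraic Morava $K$-theory attached to a formal group law of height $n$ over $\kappa$. Write $\Mot(k)$ for the category of $K$-motives of smooth projective $k$-varieties. Call a motive \emph{split} if it is a finite sum of copies of the unit $\bone$.

\begin{thmx}\label{A}
There is an injective homomorphism
\[
\Br_n(k)\longrightarrow\Pic(\Mot(k)),\qquad \alpha\mapsto L_\alpha,
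\]
compatible with extension of the field $k$.
\end{thmx}

These motives admit an intrinsic characterization.

\begin{thmx}\label{B}
Suppose $\mu_p\subset k$. The following are equivalent for $N\in\Mot(k)$.
\begin{enumerate}
\item $N_F$ is split for every extension $F/k$ with $K^M_{n+1}(F)/p=0$.
\item $N\cong L_{\alpha_1}\oplus\cdots\oplus L_{\alpha_m}$ for some $\alpha_1,\ldots,\alpha_m\in\Br_n(k)$.
\end{enumerate}
The classes $\alpha_i$ are then unique up to order, and $N$ splits over an extension of $k$ if and only if they all vanish there.
\end{thmx}

They also have consequences in Galois cohomology. Following \cite{DV25}, call a smooth projective variety $X$ \emph{isotropic} if the pushforward $K(X)\to\kappa$ is nonzero. This is a condition on the Chern numbers of varieties mapping to $X$.

\begin{thmx}\label{C}
Let $X$ be a connected isotropic variety, and let $A$ be the kernel of $\Br_n(k)\to\Br_n(k(X))$. Then $A$ is finite, and $\bigoplus_{\alpha\in A}L_\alpha$ is a direct summand of the motive of $X$. If $A\cong\bigoplus_i\Z/p^{r_i}$, then
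\[
\frac{p^n-1}{p-1}\sum_i(p^{r_i}-1)\leq\dim X.
\]
\end{thmx}

\begin{remark}
For $p=2$ and classes of order $2$, an embedding as in Theorem~\ref{A} is the theorem of \cite{LS25}. Our construction does not use quadratic forms, and applies to all primes and to classes of any order. For a single symbol, the Morava motive underlying the Rost motive was studied in \cite{SS21}. We work with an ungraded theory and algebraically closed coefficients so that it breaks into invertible summands at odd primes as well.
\end{remark}

\begin{remark}
Sechin and Semenov \cite{SS21} proposed a guiding principle: the $K(n)$-motive of a projective homogeneous variety should split exactly when its $p$-primary cohomological invariants of degree at most $n+1$ vanish. They verified this for quadrics and for the Rost invariant. Theorem~\ref{B} is a form of this principle that holds for all smooth projective varieties. Condition (1) plays the role of the vanishing of the lower invariants, and the theorem then produces the invariants of degree $n+1$.
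\end{remark}

\begin{remark}
For a norm variety, Theorem~\ref{C} says that the kernel has order at most $p$. This case is due to Orlov--Vishik--Voevodsky \cite{OVV07} and Merkurjev--Suslin \cite{MS10}, and it is an input to our proof. Equality holds in Theorem~\ref{C} for a product of norm varieties of linearly independent symbols. When $n=1$, it also holds for the Severi--Brauer variety of an algebra of degree and period $p^r$. Section~\ref{sec:splitting} gives applications to canonical dimension and to hypersurfaces.
\end{remark}

\begin{remark}
We do not compute the whole Picard group. When $\mu_p\subset k$, Theorem~\ref{B} shows that an invertible motive not of the form $L_\alpha$ stays nontrivial over some field with $K^M_{n+1}/p=0$. We do not classify the invertible motives over such fields.
\end{remark}

Subsection~\ref{ssec:conventions} collects our notation, and Subsection~\ref{ssec:outline} describes the strategy of the proofs.

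\subsection{Conventions}\label{ssec:conventions}
\begin{enumerate}
\item All fields have characteristic zero. Varieties are smooth and quasi-projective, and need not be connected.
\item We put $d=1+p+\cdots+p^{n-1}$, so that $(p-1)d=p^n-1$.
\item We write $\LL$ for the Lazard ring. All formal group laws of height $n$ over $\kappa$ are isomorphic, and we use the $p$-typical one with $v_n=1$ and $v_i=0$ for $i\neq n$. The class $[Z]\in\kappa$ of a connected projective variety thus vanishes unless $p^n-1$ divides $\dim Z$.
\item We put $C^*=\Omega^*\otimes_\LL\kappa[t]$, where $t$ has degree $-1$, $v_n=t^{p^n-1}$, and the other $v_i$ vanish. Thus $C^*/t=CH^*\otimes\kappa$ and $C^*/(t-1)=K$. The image of $C^j$ in $K$ is denoted $\Fil^j$.
\item We write classes on products as functions of several variables, and $\int_y$ for pushforward along the variable $y$. A morphism $M(X)\to M(Y)$ in $\Mot(k)$ is a class $f(x,y)\in K(X\times Y)$. The composite of $f$ and $g$ is $\int_y f(x,y)g(y,z)$.
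\item For a presheaf $G$ of abelian groups, $\check H^1(X,G)$ is the group of \emph{cocycles} $u\in G(X^2)$, satisfying $u(x,y)u(y,z)=u(x,z)$, modulo \emph{coboundaries} $f(x)/f(y)$. We write $\cX$ and $\cY$ for the \v Cech nerves of $X$ and $Y$.
\item If $X$ is connected, with generic point $\xi$, we write $u_\xi$ for the restriction of a class $u$ on $X^2$ to $\xi\times X=X_{k(X)}$.
\item A variety $X$ \emph{splits} $\alpha\in\Br_n(k)$ if $\alpha$ vanishes at its generic points. Such classes form a subgroup $\Br_n(X/k)$.
\item We use the norm residue theorem \cite{Voe11} freely. When $\mu_p\subset k$, it identifies $K^M_{n+1}(k)/p$ with the $p$-torsion of $\Br_n(k)$, after a choice of root of unity.
\end{enumerate}

\subsection{Outline of proof}\label{ssec:outline}
At height one, a Brauer class that is split by $X$ gives a cocycle of line bundles on $X^2$. The classes of these line bundles are units in $K$-theory, and they can be used to twist a projector on the motive of $X$. We find a replacement for each of these steps at height $n$.

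In Section~\ref{sec:first} we show that every class in $\Br_n(k)$ is split by an isotropic variety, and that a cocycle of units on an isotropic variety defines an invertible motive. Section~\ref{sec:construction} produces the cocycle. The role of line bundles is played by degree $d$ classes in algebraic $BP\langle n-1\rangle$-cohomology. The main point is that these classes can be exponentiated to units of $K$. We first find the exponential in topology, using Wilson's description of the spaces in the spectrum $BP\langle n-1\rangle$. We then transport it to all varieties by Vishik's theorem on unstable operations.

Injectivity and Theorem~\ref{B} both reduce to statements about one norm variety, which are proved in Section~\ref{sec:symbol}. There we use the results of Rost, Voevodsky and Merkurjev--Suslin on such varieties. Descent of Morava motives along function fields was developed for quadrics in \cite{LS25}. Theorem~\ref{C} is proved in Section~\ref{sec:splitting}, by an orthogonality relation like that for characters.

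\section{First reductions}\label{sec:first}

We use the following properties of $K$, which it inherits from algebraic cobordism \cite[\S\S3.2, 4.4]{LM07}. There is a localization sequence, and $K$ commutes with filtered unions of base fields. In particular, restriction to the generic fiber of a morphism is surjective. For connected $X$, restriction to the generic point is a ring homomorphism $K(X)\to\kappa$ called the \emph{rank}. It is compatible with pullbacks and field extensions. Its kernel is $\Fil^1$, and is spanned by classes $[Z\to X]$ with $\dim Z<\dim X$. The filtration $\Fil^*$ is multiplicative and vanishes above $\dim X$. Hence a class is a unit if and only if its rank is nonzero.

Isotropy is preserved by products and field extensions. If $X\to X'$ is a morphism of projective varieties and $X$ is isotropic, then so is $X'$.

\begin{lemma}\label{lem:transitive}
Let $f\colon Z\to X$ be a morphism of projective varieties. If $X$ is connected and isotropic, and the generic fiber of $f$ is isotropic over $k(X)$, then $Z$ is isotropic.
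\end{lemma}
\begin{proof}
Choose a class of integral $1$ on the generic fiber, and extend it to $e\in K(Z)$. Then $f_*e$ has rank $1$, so it is a unit. By the projection formula, $f_*\colon K(Z)\to K(X)$ is surjective.
\end{proof}

Our supply of isotropic varieties comes from the following theorem of Rost.

\begin{theorem}[{\cite[Theorem 1.21]{SJ06}}]\label{thm:norm}
Suppose $\mu_p\subset k$, and let $a\in K^M_{n+1}(k)/p$ be a nonzero symbol. There is a geometrically connected projective $p$-generic splitting variety $Y$ for $a$, of dimension $p^n-1$. It is a $\nu_n$-variety: its additive Chern number is not divisible by $p^2$.
\qed
\end{theorem}

We call $Y$ a \emph{norm variety} for $a$. Modulo $p$ and decomposables, its class in $\LL$ is a nonzero multiple of $v_n$. Decomposables of this dimension vanish in $\kappa$. Thus $[Y]\neq0$ in $\kappa$, and $Y$ is isotropic.

\begin{proposition}\label{prop:splitting}
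Every finite subset of $\Br_n(k)$ is split by a connected isotropic variety.
\end{proposition}
\begin{proof}
Call an extension of $k$ \emph{good} if it is the function field of a connected isotropic variety. The field $k(\mu_p)$ is good, as its degree is prime to $p$. Suppose $F=k(X)$ is good and $Y$ is a norm variety over $F$. By resolution of singularities, $Y$ is the generic fiber of a morphism $Z\to X$ of projective varieties. So $F(Y)$ is good by Lemma~\ref{lem:transitive}.

Suppose now that $\alpha$ has order $p^r>1$ over a good field containing $\mu_p$. Then $p^{r-1}\alpha$ is a sum of symbols. Splitting these one at a time, we reach a good field over which $\alpha$ has smaller order. The proposition follows by induction.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $X$ be isotropic. There is an injective homomorphism
\[
\check H^1(X,K^\times)\to\Pic(\Mot(k)),\qquad u\mapsto L(u),
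\]
compatible with field extensions and with pullback along morphisms of isotropic varieties. Each $L(u)$ is a direct summand of $M(X)$.
\end{proposition}
\begin{proof}
Choose $e\in K(X)$ with $\int e=1$. For a cocycle $u$, the class $u(x,y)e(y)$ is a projector, since
\[
\int_y u(x,y)e(y)u(y,z)e(z)=u(x,z)e(z).
\]
Let $L(u,e)\subset M(X)$ be its image.

Let $h\colon X'\to X$ be a morphism, let $e'\in K(X')$ have integral $1$, and let
\[
u'(x',y')=u(hx',hy')\,c(y')/c(x')
\]
for a unit $c\in K(X')$. Put $g(x,x')=u(x,hx')c(x')$. Then
\[
g(x,x')/g(y,x')=u(x,y),\qquad g(x,y')/g(x,x')=u'(x',y').
\]
It follows that $g(x,x')e'(x')$ and $g(x,x')^{-1}e(x)$ are inverse isomorphisms between $L(u,e)$ and $L(u',e')$. So $L(u)=L(u,e)$ depends only on the class of $u$, and is compatible with pullback. Pulling back from $\Spec k$ gives $L(1)\cong\bone$. The motive $L(u)\otimes L(u')$ is defined by the external product of $u$ and $u'$, a cocycle for the variety $X\times X$. Pulling back along the diagonal identifies it with $L(uu')$. Thus $L$ is a homomorphism to the Picard group.

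Suppose $L(u)\cong\bone$. Then the projector factors as $u(x,y)e(y)=f(x)s(y)$ with $f,s\in K(X)$. Put $c(x)=\int_y u(y,x)s(y)$. Since $u(y,x)=u(x,y)^{-1}$, we have $fc=\int e=1$. The cocycle identity gives $c(y)=c(x)u(x,y)$, so $u$ is a coboundary.
\end{proof}

\begin{lemma}[Orthogonality]\label{lem:orth}
Let $X$ be connected and isotropic, and let $u$ be a cocycle with $L(u)\not\cong\bone$. Then $\int u_\xi\, c=0$ for every $c\in K(X)$.
\end{lemma}
\begin{proof}
The integral is the rank of $f(x)=\int_y u(x,y)c(y)$, and $f(x)=u(x,y)f(y)$. If the rank were nonzero, then $f$ would be a unit and $u$ would be a coboundary.
\end{proof}

\section{Construction of the motives}\label{sec:construction}

By Propositions~\ref{prop:splitting} and \ref{prop:descent}, it is enough to construct natural homomorphisms $\Br_n(X/k)\to\check H^1(X,K^\times)$. These will factor through the oriented theory
\[
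B^*=\Omega^*\otimes_\LL\Z_{(p)}[v_1,\ldots,v_{n-1}].
\]
For $x\in B^j(X)$, write $\bar x$ for its image in $CH^j(X)/p$.

\subsection{An exponential operation}

The construction rests on the following result.

\begin{theorem}\label{thm:exp}
There are a constant $\lambda\in\kappa^\times$ and maps $\psi\colon B^d(X)\to C^d(X)$, natural in the variety $X$ and in the field $k$, such that $\psi(0)=0$ and
\begin{equation}\label{eq:psi}
\psi(x+y)=\psi(x)+\psi(y)+t^d\psi(x)\psi(y),\qquad \psi(x)\equiv\lambda\bar x\pmod t.
\end{equation}
\end{theorem}

Setting $t=1$, we obtain a natural homomorphism
\[
\chi=1+\psi\colon B^d(X)\longrightarrow 1+\Fil^dK(X)\subset K(X)^\times.
\]

We begin the proof in topology. Put
\[
W=\Omega^\infty\Sigma^{2d}BP\langle n-1\rangle,\qquad W'=\Omega^\infty\Sigma^{2d}BP.
\]
Wilson proved that $H_*(W';\Z_{(p)})$ is a polynomial algebra on generators of even degree \cite{Wil73}, and that $W'\to W$ has a section \cite{Wil75}. Hence $W'\simeq W\times W''$, where $W''$ is the fiber, and $H_*(W;\Z_{(p)})$ is free and even. The lowest homotopy group of $W''$ is $\pi_{2pd}=\Z_{(p)}\cdot v_n$. Write $b$ for the Hurewicz image of $1\in\pi_{2d}$ in any homology theory of $W$ or $W'$.

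The next lemma is a counterpart of a relation that Ravenel and Wilson \cite{RW80} found in the Morava $K$-theory of $K(\Z/p,n)$.

\begin{lemma}\label{lem:frob}
In the Pontryagin ring $BP_*(W)\otimes_{BP_*}\F_p[v_n]$, we have $b^p=c\,v_nb$ for some $c\in\F_p^\times$.
\end{lemma}
\begin{proof}
We first check that $b^p=0$ in $H_*(W;\F_p)$. We have
\[
H\F_p=BP\langle n-1\rangle/(p,v_1,\ldots,v_{n-1}).
\]
The composite of the $n$ boundary maps deloops to an infinite loop map $K(\Z/p,n)\to W$. Up to a unit, it pulls the fundamental class back to $Q_0\cdots Q_{n-1}\iota_n$, where the $Q_i$ are the Milnor primitives. This class is nonzero, since its restriction to $(B\Z/p)^n$ is a Moore determinant. So $b$ comes from $H_{2d}(K(\Z/p,n);\F_p)$. The homology of $K(\Z/p,n)$ is a tensor product of exterior and divided power algebras, and therefore $b^p=0$.

On the other hand, $b^p\neq0$ in the polynomial ring $H_*(W';\F_p)$. By the product decomposition, the kernel of $H_{2pd}(W';\F_p)\to H_{2pd}(W;\F_p)$ has dimension one, and is spanned by the Hurewicz image of $v_n$. This Hurewicz image is therefore $c'b^p$ with $c'\neq0$.

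Let $h$ be the Hurewicz image of $v_n\in\pi_{2pd}W'$ in $\widetilde{BP}_*(W')\otimes_{BP_*}\F_p[v_n]$. This module is free, its reduction modulo $v_n$ is $\widetilde H_*(W';\F_p)$, and in degree $2pd-2(p^n-1)=2d$ it is spanned by $b$. Hence
\[
h=c'b^p+c''v_nb
\]
for some $c''\in\F_p$. The stabilization map to $\F_p[v_n]\otimes_{BP_*}BP_*BP$ kills products of reduced classes. It sends $b$ to $1$ and $h$ to $\eta_R(v_n)=v_n$. So $c''=1$. Finally, $h$ maps to zero in the homology of $W$, as $v_n$ vanishes in $\pi_*W$.
\end{proof}

\begin{lemma}\label{lem:character}
There is a homomorphism of graded $\kappa[t]$-algebras
\[
\phi\colon BP_*(W)\otimes_{BP_*}\kappa[t]\to\kappa[t]
\]
with $\phi(b)=\lambda t^d$ for some $\lambda\neq0$.
\end{lemma}
\begin{proof}
Setting $t=1$, we need a $\kappa$-point of $R=BP_*(W)\otimes_{BP_*}\kappa$ at which $b$ is nonzero. The ring $R$ is a commutative Hopf algebra of countable dimension. The element $b$ is nonzero and primitive, and $b^p=cb$ by Lemma~\ref{lem:frob}. So $b$ is not nilpotent, and the Hopf subalgebra $\kappa[b]$ has a $\kappa$-point at which $b$ is nonzero.

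Write $R$ as the union of an increasing sequence of finitely generated Hopf subalgebras, starting with $\kappa[b]$. Each inclusion is faithfully flat, hence surjective on $\kappa$-points because $\kappa$ is algebraically closed. The point therefore extends to $R$.
\end{proof}

To pass to varieties, we use the following theorem of Vishik.

\begin{theorem}[{\cite[\S5]{Vis20}}]\label{thm:vishik}
Let $E^*=\Omega^*\otimes_\LL R$ for a graded $\LL$-algebra $R$, and let $D^*$ be an oriented theory with localization on $k$-varieties. Natural transformations of pointed sets $E^i\to D^*$ correspond bijectively to families of pointed maps $E^i((\PP^\infty)^r)\to D^*((\PP^\infty)^r)$, for $r\geq0$, that commute with pullback along permutations and partial diagonals, Segre embeddings, point embeddings and projections. Operations in several variables are likewise determined by their values on products of projective spaces.
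\qed
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Put $P=(\C\PP^\infty)^r$. We have $B^d((\PP^\infty)^r)=[P,W]$, and $C^*((\PP^\infty)^r)$ is the graded $\kappa[t]$-linear dual of $BP_*(P)\otimes_{BP_*}\kappa[t]$. These identifications respect the pullbacks in Theorem~\ref{thm:vishik}.

Let $\epsilon$ be the augmentation of $BP_*(W)\otimes_{BP_*}\kappa[t]$. Its kernel is free on $b$ and on classes of degree greater than $2d$. Hence $\phi-\epsilon$ is divisible by $t^d$. For $x\colon P\to W$, define
\[
\psi(x)=t^{-d}(\phi-\epsilon)\circ x_*.
\]
This is natural for continuous maps between the spaces $P$. Since $\phi$ is a ring homomorphism, $1+t^d\psi(x)=\phi\circ x_*$ carries sums to products. As $t$ is not a zero divisor here, we obtain the first identity of \eqref{eq:psi}. Modulo $t$, the functional $t^{-d}(\phi-\epsilon)$ is $\lambda$ times the fundamental class of $W$, which gives the second.

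By Theorem~\ref{thm:vishik}, $\psi$ extends uniquely to all $k$-varieties and still satisfies \eqref{eq:psi}. For an extension $F/k$, the operations $\psi(x_F)$ and $\psi(x)_F$ take values in the oriented theory $X\mapsto C^*(X_F)$. They agree on products of projective spaces, so they are equal.
\end{proof}

\subsection{From Galois cohomology to cocycles}

Let $X$ be nonempty and projective, and let $\Lambda$ be $\Z/p$ or $\Q_p/\Z_p$. Write $\cH^{n+1}$ for the Zariski sheaf associated to $H^{n+1}_{\text{\'et}}(-,\Lambda(n))$. The \'etale cohomology of $\cX$ is that of $k$. The norm residue theorem therefore gives an exact sequence
\begin{equation}\label{eq:BL}
0\to H^{n+1,n}(\cX;\Lambda)\to H^{n+1}(k,\Lambda(n))\to H^0(\cX,\cH^{n+1})\to H^{n+2,n}(\cX;\Lambda).
\end{equation}
Sections of $\cH^{n+1}$ are detected at generic points by the Bloch--Ogus theorem. Hence
\[
\Br_n(X/k)=H^{n+1,n}(\cX;\Q_p/\Z_p).
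\]

Extend $v_1,\ldots,v_{n-1}$ to polynomial generators of $\LL_{(p)}$ by adjoining elements of the kernel of $\LL_{(p)}\to\Z_{(p)}[v_1,\ldots,v_{n-1}]$. Let $\mathbf B$ be the quotient of $MGL_{(p)}$ by the adjoined generators. For a variety $Z$, we have $MGL^{2j,j}(Z)=\Omega^j(Z)$ and $MGL^{i,j}(Z)=0$ for $i>2j$ \cite{Lev09,Hoy15}. It follows that
\[
\mathbf B^{2j,j}(Z)=B^j(Z),\qquad \mathbf B^{i,j}(Z)=0\ \text{ for } i>2j.
\]
Thus the mapping spectra from the terms of $\cX$ to $\Sigma^{2d,d}\mathbf B$ form a connective cosimplicial spectrum. Projection to $\pi_0$ gives an edge homomorphism
\begin{equation}\label{eq:edge}
\mathbf B^{2d+1,d}(\cX)\to\check H^1(X,B^d).
\end{equation}
In the same way there is an edge homomorphism $H^{2d+1,d}(\cX;\Z/p)\to\check H^1(X,CH^d/p)$, compatible with \eqref{eq:edge}.

The Hopkins--Morel--Hoyois theorem \cite{Hoy15} identifies $\mathbf B/(v_1,\ldots,v_{n-1})$ with $H\Z_{(p)}$. Put $s=\sum_{i=1}^{n-1}(p^i-1)=d-n$. The Bockstein, followed by the boundary maps for $v_1,\ldots,v_{n-1}$, is a map
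\[
q\colon H(\Q_p/\Z_p)\to\Sigma^{1,0}H\Z_{(p)}\to\Sigma^{2s+n,s}\mathbf B.
\]
We fix it over $\Q$ and extend it to $k$ by base change. It sends $H^{n+1,n}$ to $\mathbf B^{2d+1,d}$. Composing with \eqref{eq:edge}, we obtain a homomorphism
\[
\Br_n(X/k)\to\check H^1(X,B^d),\qquad\alpha\mapsto x_\alpha,
\]
natural in $X$ and $k$.

\begin{lemma}\label{lem:milnor}
The composite $H\Z/p\to H(\Q_p/\Z_p)\xrightarrow{q}\Sigma^{2s+n,s}\mathbf B\to\Sigma^{2s+n,s}H\Z/p$ is a nonzero multiple of $Q_0\cdots Q_{n-1}$.
\end{lemma}
\begin{proof}
The motivic Steenrod algebra is free over the motivic cohomology of the base field on the Milnor basis \cite{Voe10}. A basis element containing $l$ of the $Q_i$ has bidegree $(2w+l,w)$, where $w$ is at least the sum of their weights. The coefficients lie in bidegrees $(i,j)$ with $i\leq j$ and $j\geq0$. So every operation of bidegree $(2s+n,s)$ is an $\F_p$-multiple of $Q_0\cdots Q_{n-1}$. The Betti realization of our operation is the composite of the Bocksteins for $p,v_1,\ldots,v_{n-1}$. This is a unit multiple of the topological $Q_0\cdots Q_{n-1}$, so it is nonzero.
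\end{proof}

Given $\alpha\in\Br_n(k)$, use Proposition~\ref{prop:splitting} to choose an isotropic variety $X$ splitting it, and define
\[
L_\alpha=L(\chi(x_\alpha)).
\]

\begin{proposition}\label{prop:hom}
The assignment $\alpha\mapsto L_\alpha$ is a well-defined homomorphism $\Br_n(k)\to\Pic(\Mot(k))$, compatible with field extensions.
\end{proposition}
\begin{proof}
Two choices $X$ and $X'$ both receive morphisms from the isotropic variety $X\times X'$. They give the same motive by Proposition~\ref{prop:descent} and naturality. Any two classes are split by a common isotropic variety, on which $L_\alpha$ is given by a composite of three homomorphisms. All three are compatible with field extensions.
\end{proof}

\section{The case of a symbol}\label{sec:symbol}

Let $F$ be a field containing $\mu_p$, let $a\in K^M_{n+1}(F)/p$ be a nonzero symbol, and let $Y$ be a norm variety for $a$. Write $\delta\in H^{n+1,n}(\cY;\Z/p)$ for the class corresponding to $a$ under \eqref{eq:BL}. Choose a cocycle $x$ on $Y^2$ representing $x_a$, and put $u=\chi(x)$. We will need two known results.

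\begin{theorem}\label{thm:rost}
\leavevmode
\begin{enumerate}
\item (Voevodsky \cite[\S5]{Voe11}, Rost \cite{Ros07}.) Let $\rho\in CH^d(Y^2)/p$ be a cocycle representing the image of $\mu=Q_0\cdots Q_{n-1}\delta$ in $\check H^1(Y,CH^d/p)$. Then the zero-cycle $\rho_\xi^{p-1}$ has nonzero degree in $\F_p$.
\item (Merkurjev--Suslin \cite[Theorem 1.15]{MS10}.) The group $H^{n+2,n}(\cY;\Z_{(p)})$ is generated by the Bockstein of $\delta$, and $H^{n+3,n}(\cY;\Z_{(p)})=0$.\qed
\end{enumerate}
\end{theorem}

The class $\rho$ is Rost's basic correspondence. In Voevodsky's terms, it arises from a lift of the motive of $Y$ to the extension $M_\mu$ defined by $\mu$. The $(p-1)$st symmetric power of this lift maps the motive of $Y$ to the Rost motive. Up to sign, $\deg\rho_\xi^{p-1}$ is the value of this map on the fundamental class. Its nonvanishing is what exhibits the Rost motive as a summand in \cite[Theorem 5.16]{Voe11}.

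The rational motivic cohomology of $\cY$ is that of $F$, which vanishes in weight $n$ and degrees above $n$. So part (2) and \eqref{eq:BL}, with $\Lambda=\Q_p/\Z_p$, give an exact sequence
\begin{equation}\label{eq:MS}
0\to\Z/p\xrightarrow{a}\Br_n(F)\to H^0(\cY,\cH^{n+1})\to0.
\end{equation}

\subsection{Injectivity}

\begin{lemma}\label{lem:rankzero}
Every class of rank zero in $K(Y)$ has integral zero.
\end{lemma}
\begin{proof}
Such a class is a linear combination of classes $[Z\to Y]$, with $Z$ connected of dimension less than $p^n-1$. If $\dim Z>0$, then $[Z]=0$ in $\kappa$. If $\dim Z=0$, then $Z$ is the spectrum of a finite extension splitting $a$. Its degree is divisible by $p$, because $a\neq0$.
\end{proof}

\begin{proposition}\label{prop:nontrivial}
The motive $L_a$ is not isomorphic to $\bone$.
\end{proposition}
\begin{proof}
The class $(u_\xi-1)^{p-1}$ is the image of $\psi(x_\xi)^{p-1}\in C^{\dim Y}(Y_{F(Y)})$. The pushforward of the latter lies in $C^0(F(Y))=\kappa$, so it can be computed modulo $t$. By \eqref{eq:psi},
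\[
\int(u_\xi-1)^{p-1}=\lambda^{p-1}\deg\bar x_\xi^{\,p-1}.
\]
This is nonzero by Lemma~\ref{lem:milnor} and Theorem~\ref{thm:rost}(1).

Suppose $L_a\cong\bone$. By Proposition~\ref{prop:descent}, $u(y,z)=f(y)/f(z)$ for a unit $f\in K(Y)$, which we may scale to have rank $1$. Then $(u_\xi-1)^{p-1}$ is the base change of the class $(f^{-1}-1)^{p-1}\in K(Y)$. This class has rank zero, so its integral vanishes by Lemma~\ref{lem:rankzero}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Proposition~\ref{prop:hom}, only injectivity remains. Suppose $L_\alpha\cong\bone$ with $\alpha\neq0$. Passing to a multiple, we may assume that $\alpha$ has order $p$. It remains nonzero over $k(\mu_p)$, where it is a sum of symbols.

Split these symbols one at a time by function fields of norm varieties, and stop just before $\alpha$ vanishes. We obtain a field $F$, and a norm variety $Y$ for a nonzero symbol $a$ over $F$, such that $\alpha_F$ is a nonzero element of $\Br_n(Y/F)$. By \eqref{eq:MS}, $a$ is a multiple of $\alpha_F$. Then $L_a\cong\bone$, contrary to Proposition~\ref{prop:nontrivial}.
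\end{proof}

\subsection{Descent along a norm variety}

An invertible motive has endomorphism ring $\kappa$, so finite sums of invertible motives satisfy the Krull--Schmidt theorem. We now show that being a sum of motives $L_\alpha$ descends from $F(Y)$ to $F$.

\begin{lemma}\label{lem:phantom}
If $N\in\Mot(F)$ and $N_{F(Y)}=0$, then $N=0$.
\end{lemma}
\begin{proof}
Write $N$ as the image of a projector $\pi\in K(Z^2)$. We first check that $N_{F(y)}=0$ for every point $y\in Y$. By induction along a local flag of smooth subvarieties, it is enough to pass from the generic point of a variety $V$ to that of a smooth divisor $i\colon D\to V$. Shrink $V$ around the generic point of $D$, so that $\mathcal O(D)$ is trivial and $1\times\pi\in K(V\times Z^2)$ vanishes away from $D$. Then $1\times\pi=i_*c$ for some $c$. Its restriction to $D\times Z^2$ is $c_1(\mathcal O(D))c=0$.

We claim that $M(T)\otimes N=0$ for every connected projective variety $T$ with a morphism to $Y$, and argue by induction on $\dim T$. By the first step, $1\times\pi\in K(T\times Z^2)$ vanishes over a dense open subset of $T$. By localization and resolution of singularities, it is a sum of classes pushed forward along morphisms $T'\to T$ of projective varieties with $\dim T'<\dim T$.

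View $1\times\pi$ as a morphism $M(Z)\to M(T)\otimes M(Z)$. It is unchanged by composition with $\mathrm{id}\otimes\pi$. So it is a sum of morphisms factoring through the motives $M(T')\otimes N$, which vanish by induction. Hence $1\times\pi=0$. Its pushforward along the diagonal of $T$ is the projector defining $M(T)\otimes N$, and the claim follows.

In particular $M(Y)\otimes N=0$. As $Y$ is isotropic, $\bone$ is a summand of $M(Y)$, so $N=0$.
\end{proof}

\begin{lemma}\label{lem:classes}
Suppose $N\in\Mot(F)$ and $N_{F(Y)}\cong\bigoplus_iL_{\beta_i}$. Then each $\beta_i$ is in the image of $\Br_n(F)\to\Br_n(F(Y))$.
\end{lemma}
\begin{proof}
Let $p_1,p_2\colon Y^2\to Y$ be the projections. Over $F(Y^2)$, the motive $N$ is isomorphic to both $\bigoplus L_{p_1^*\beta_i}$ and $\bigoplus L_{p_2^*\beta_i}$. By Krull--Schmidt and Theorem~\ref{A}, for each $i$ there is a $j$ with $p_1^*\beta_i=p_2^*\beta_j$.

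Let $y\in Y$ be a point of codimension one. The residue of $p_2^*\beta_j$ along $y\times Y$ is zero. That of $p_1^*\beta_i$ is the image of $\partial_y\beta_i$ under the extension $F(y)(Y)/F(y)$. This extension is injective on Galois cohomology, since $Y$ has an $F(y)$-point. So $\partial_y\beta_i=0$. Thus $\beta_i$ lies in $H^0(Y,\cH^{n+1})$, and by symmetry so does $\beta_j$.

Restricting to the diagonal gives $\beta_i=\beta_j$. Hence $p_1^*\beta_i=p_2^*\beta_i$, which says that $\beta_i\in H^0(\cY,\cH^{n+1})$. Now apply \eqref{eq:MS}.
\end{proof}

\begin{lemma}\label{lem:peel}
Suppose $N\in\Mot(F)$ and $\bone$ is a summand of $N_{F(Y)}$. Then $L_{ia}$ is a summand of $N$ for some $0\leq i<p$.
\end{lemma}
\begin{proof}
Choose morphisms $\bone\to N_{F(Y)}\to\bone$ whose composite is the identity. Restriction to a generic fiber is surjective, so they extend to morphisms $f\colon M(Y)\to N$ and $g\colon N\to M(Y)$. The composite $c=g\circ f\in K(Y^2)$ restricts to $1$ at the generic point of the diagonal. So $c$ has rank $1$.

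Put $e=[Y]^{-1}\in\kappa$. Then $L_{ia}$ is the image of the projector $\pi_i=e\,u^i$. The cocycle identity gives $u(w,y)u(y',z)=u(w,z)u(y',y)$, and therefore
\[
\pi_i\circ c\circ\pi_i=\gamma_i\pi_i,\qquad\text{where}\quad\gamma_i=e\int_{y,y'}c(y,y')\,u(y',y)^i.
\]
If $\gamma_i\neq0$, then an automorphism of $L_{ia}$ factors through $N$, and we are done. So it suffices to show that $\sum_{i=0}^{p-1}\gamma_i\neq0$.

In characteristic $p$ we have $\sum_{i=0}^{p-1}u^i=(u-1)^{p-1}$. Hence $\sum\gamma_i=e\int h$, where
\[
h(y')=\int_y c(y,y')\,(u(y',y)-1)^{p-1}\in K(Y).
\]
The class $(u_\xi-1)^{p-1}$ lies in $\Fil^{\dim Y}$, so multiplication by a class of rank $1$ does not change it. The rank of $h$ is therefore
\[
\int(u_\xi-1)^{p-1}=\sum_{i=0}^{p-1}\int u_\xi^i=[Y],
\]
by Lemma~\ref{lem:orth} and Theorem~\ref{A}. Now Lemma~\ref{lem:rankzero} gives $\int h=[Y]^2$, and so $\sum\gamma_i=[Y]\neq0$.
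\end{proof}

\begin{proposition}\label{prop:step}
If $N\in\Mot(F)$ and $N_{F(Y)}$ is a sum of motives $L_\beta$, then $N$ is a sum of motives $L_\alpha$.
\end{proposition}
\begin{proof}
We induct on the number $m$ of summands of $N_{F(Y)}$. The case $m=0$ is Lemma~\ref{lem:phantom}. If $m>0$, then by Lemma~\ref{lem:classes} one of the summands is the base change of $L_\alpha$ for some $\alpha\in\Br_n(F)$. Applying Lemma~\ref{lem:peel} to $N\otimes L_{-\alpha}$, we find that $N\cong L_{\alpha+ia}\oplus N'$. By Krull--Schmidt, $N'_{F(Y)}$ is a sum of $m-1$ motives $L_\beta$, so the inductive hypothesis applies to $N'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
If $\mu_p\subset F$ and $K^M_{n+1}(F)/p=0$, then $\Br_n(F)=0$. So (2) implies (1). The final sentence of the theorem follows from Krull--Schmidt and Theorem~\ref{A}.

Assume (1). We use Merkurjev's tower construction. Split all symbols of $k$ in turn by function fields of norm varieties, taking unions at limit ordinals, and repeat this countably many times. The result is a continuous well-ordered chain of fields $F_\gamma$ with $F_0=k$. Each $F_{\gamma+1}$ is the function field of a norm variety over $F_\gamma$, and the last field has $K^M_{n+1}/p=0$. By assumption, $N$ is split over this last field.

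Let $\gamma$ be least such that $N_{F_\gamma}$ is a sum of motives $L_\beta$. It is not a limit ordinal, because Galois cohomology and $K$ commute with filtered unions of fields. It is not a successor, by Proposition~\ref{prop:step}. So $\gamma=0$.
\end{proof}

\section{Splitting varieties}\label{sec:splitting}

We now drop the assumption that $\mu_p\subset k$.

\begin{proof}[Proof of Theorem~\ref{C}]
Let $A'=\bigoplus_i\Z/p^{r_i}\cdot\alpha_i$ be a finite subgroup of $A=\Br_n(X/k)$. Choose cocycles $x_i$ representing the classes $x_{\alpha_i}$, and put $u_i=\chi(x_i)$. In $K(X^2)$, consider
\[
z=\prod_i(u_i-1)^{p^{r_i}-1}=\sum_{0\leq j_i<p^{r_i}}\ \prod_iu_i^{j_i}.
\]
The terms on the right are cocycles defining the motives $L_\alpha$, one for each $\alpha\in A'$. By Theorem~\ref{A}, only the term $1$ defines the trivial motive. Choose $e\in K(X)$ with $\int e=1$. Lemma~\ref{lem:orth} gives $\int z_\xi\,e=1$, so $z_\xi\neq0$.

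Each $u_i-1$ lies in $\Fil^d$. Thus $z_\xi$ is a nonzero element of filtration $d\sum_i(p^{r_i}-1)$ on $X_{k(X)}$, and hence
\[
d\sum_i(p^{r_i}-1)\leq\dim X.
\]
This bounds the order of $A'$. As $A$ is a torsion group, it is finite, and we may take $A'=A$.

Each $L_\alpha$ with $\alpha\in A$ is a summand of $M(X)$ by construction. The inclusions and projections give morphisms $\bigoplus L_\alpha\to M(X)\to\bigoplus L_\alpha$. The matrix of the composite has identities on the diagonal. Its other entries are morphisms between nonisomorphic objects with endomorphism ring $\kappa$, so they lie in the radical. The composite is therefore invertible.
\end{proof}

We end with three consequences. The first is one direction of the guiding principle in degree $n+1$, for arbitrary varieties.

\begin{corollary}
Let $X$ be a connected projective variety whose motive in $\Mot(k)$ is split. Then $\Br_n(k)\to\Br_n(k(X))$ is injective.
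\end{corollary}
\begin{proof}
The motive $M(X)$ is nonzero, since $X$ has a point over $\bar k$. So it has $\bone$ as a summand, and there are $f,g\in K(X)$ with $\int fg=1$. Thus $X$ is isotropic. If $X$ splits $\alpha$, then $L_\alpha$ is a summand of a split motive. Hence $L_\alpha\cong\bone$, and $\alpha=0$.
\end{proof}

The second is a lower bound for the canonical dimension of a group of cohomology classes. For $n=1$, sharper bounds in terms of the index are due to Karpenko and Merkurjev \cite{KM08}.

\begin{corollary}
Let $A\cong\bigoplus_i\Z/p^{r_i}$ be a finite subgroup of $\Br_n(k)$. There is an extension $F/k$ splitting $A$ such that every intermediate field splitting $A$ has transcendence degree at least $d\sum_i(p^{r_i}-1)$ over $k$.
\end{corollary}
\begin{proof}
Take $F=k(X)$, where $X$ is a connected isotropic variety splitting $A$. An intermediate field is the function field of a connected projective variety $X_0$. There is a projective variety $X'$ with a birational morphism to $X$ and a morphism to $X_0$. By Lemma~\ref{lem:transitive}, $X'$ is isotropic, and hence so is $X_0$. If $X_0$ splits $A$, the inequality in the proof of Theorem~\ref{C} applies to it.
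\end{proof}

The third concerns hypersurfaces in the range of Lang's condition $C_n$.

\begin{corollary}
Let $X\subset\PP^N_k$ be a smooth hypersurface of degree $m\geq2$, with $m^n\leq N$. Then the kernel of
\[
H^{n+1}(k,\Q/\Z(n))\to H^{n+1}(k(X),\Q/\Z(n))
\]
is finite.
\end{corollary}
\begin{proof}
The variety $X$ has a zero-cycle of degree $m$, so the kernel is killed by $m$. It therefore suffices to treat one prime $p$ at a time. Let $p^r$ be the $p$-part of $m$. In $K(\PP^N)=\kappa[h]/(h^{N+1})$, the class of $X$ is the $m$-series $[m](h)$. This is a unit multiple of $h^{p^{rn}}$, and $p^{rn}\leq N$. So some multiple of it is the class $h^N$ of a point. By the projection formula $X$ is isotropic, and Theorem~\ref{C} applies.
\end{proof}

\end{document}
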